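\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The sharp H\"older threshold for blowup of the Boussinesq equations on $\R^3$ with dissipative temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inviscid, heat-conducting Boussinesq system for axisymmetric flows without swirl. Gao, Zhang and Zhang obtained blowup from a $C^{1,\alpha}$ velocity with very small $\alpha$ and a small odd temperature. We show that the threshold is $\alpha=1/3$, whatever the temperature. For every smooth, compactly supported, axisymmetric initial temperature there is a compactly supported vorticity with modulus of continuity $h^{1/3}|\log h|^N$ whose solution blows up in finite time. Every compactly supported $C^{1/3}$ vorticity gives a global solution. The logarithmic modulus improves the known results even for the Euler equations without swirl. The singular datum comes from a fixed point argument, in which each particle carries the largest value of a prescribed function that it will ever meet.
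\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about singularities in an inviscid incompressible fluid that conducts heat and is driven by buoyancy. The velocity $u$, pressure $p$ and temperature $\theta$ satisfy
\begin{equation}\label{eq}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=\theta e_3,\qquad x\in\R^3,\ t>0,\\
\partial_t\theta+u\cdot\nabla\theta=\Delta\theta,\\
\operatorname{div}u=0,\qquad (u,\theta)|_{t=0}=(u_0,\theta_0).
\end{cases}
\end{equation}

For $\theta_0=0$ this is the Euler system, whose regularity is governed by the maximum of the vorticity $\omega=\curl u$ \cite{BKM}. Consider axisymmetric Euler flows without swirl, with compactly supported $C^\alpha$ vorticity. They are global for $\alpha>1/3$ by Danchin \cite{Dan}, and for $\alpha=1/3$ by Shao, Wei and Zhang \cite{SWZ}.

Blowup for small $\alpha$ was discovered by Elgindi \cite{E}, and Elgindi, Ghoul and Masmoudi \cite{EGM} obtained it with finite energy. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a multiscale construction. In 2026 each exponent $\alpha<1/3$ was reached by Shkoller \cite{Shk}, by Chen \cite{Chen}, and by Shao, Wei, Zhang and Zhang \cite{SWZZ}. Bang and Cheskidov \cite{BC} then found one singular datum that lies in all these spaces. Outside the swirl-free axisymmetric class, Euler blowup from smooth data has been obtained in the recent preprints \cite{OAI,Zh,ABC,SWZ2}.

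Less is known when the temperature is present. The planar version of \eqref{eq} is globally regular \cite{Chae}. Hmidi and Rousset \cite{HR} proved global regularity of \eqref{eq} for swirl-free axisymmetric velocities in $H^s$, $s>5/2$. In the other direction, Gao, Zhang and Zhang \cite{GZZ} perturbed Elgindi's profile and obtained blowup in $C^{1,\alpha}$. Their stability theorem takes $\alpha<10^{-14}$, and their $\theta_0\not\equiv0$ is small and odd in $x_3$. We know of no other blowup result for \eqref{eq} with nonconstant temperature.

\subsection{Main result}
A solution on $[0,T)$ is a pair $(u,\theta)\in C([0,T);L^2)\cap L^\infty_{\rm loc}([0,T);W^{1,\infty})$ that satisfies \eqref{eq} in distributions. It is determined by its data; see \eqref{stab}.

\begin{thm}\label{main}
There are absolute constants $N$ and $C$ with the following property. Let $\theta_0\in C_c^\infty(\R^3)$ be axisymmetric. Let $u_b\in L^2$ be divergence free and axisymmetric without swirl, with $\omega_b=\curl u_b\in C_c^\infty$, and let $0<\delta\le1/5$. For every sufficiently small $T>0$ there is a divergence-free $u_0\in L^2$, axisymmetric without swirl, such that:
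\begin{enumerate}
\item[(i)] $\omega_0-\omega_b$ is supported in $\{|x|\le\delta\}$ and is bounded there by $C\log(1/|x|)$. For some $C_*<\infty$,
\begin{equation}\label{modulus}
|\omega_0(x)-\omega_0(x')|\le C_*\,m(|x-x'|),\qquad m(h)=h^{1/3}\log^N(e+1/h).
\end{equation}
\item[(ii)] The solution of \eqref{eq} exists on $[0,T)$. It satisfies $u\in C([0,T);L^2\cap C^{1,\alpha})$ for every $0<\alpha<1/3$, and $\sup_{t<T}\|\theta(t)\|_{C^{2,1/10}}<\infty$.
\item[(iii)] It blows up at time $T$. More precisely, $\|\omega(t)\|_{L^\infty}\ge C^{-1}(T-t)^{-1}$, and along a particle trajectory $x_*(t)$ on the axis,
\[
\nabla u(x_*(t),t)=\sigma_*(t)\operatorname{diag}(1,1,-2),\qquad C^{-1}\le(T-t)^2\sigma_*(t)\le C.
\]
\end{enumerate}
\end{thm}

The logarithm in \eqref{modulus} cannot be removed.

\begin{thm}\label{global}
Let $\theta_0\in C_c^\infty(\R^3)$ be axisymmetric. Let $u_0\in L^2$ be divergence free and axisymmetric without swirl, with $\omega_0\in C^{1/3}_c(\R^3)$. Then \eqref{eq} has a global solution, and $u\in L^\infty_{\rm loc}([0,\infty);C^{1,1/3})$.
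\end{thm}

\begin{rem}
Theorem \ref{main} extends the range of exponents in \cite{GZZ} to the optimal one, and the temperature is prescribed, with no condition on its size or parity. By (i), $u_0\to u_b$ in $H^1$ as $\delta\to0$. So blowup data accumulate in $H^1$ at every background $u_b$ as above. The scaling $(\lambda u,\lambda^3\theta)(\lambda x,\lambda^2t)$ with $\lambda=\sqrt T$ moves the blowup time to $1$.
\end{rem}

\begin{rem}
For $\theta_0=0$ the closest result is \cite{BC}. Its $j$-th ring has radius $e^{-L_j}$ and amplitude comparable to $e^{-L_j/3}\exp\big(L_j/(3j+3)\big)$, where $L_j$ is a constant multiple of $100^j(j+1)!$. That datum therefore violates \eqref{modulus} for every $N$.

Our datum, on the other hand, is not explicit. We do not claim that it is smooth away from one point, as in \cite{BC,SWZZ}, or that the blowup is asymptotically self-similar, as in \cite{GZZ,Chen,SWZZ}. We do not determine the best $N$, and we do not treat velocities outside the swirl-free axisymmetric class.
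\end{rem}

We now describe the proof of Theorem \ref{main}. Suppose the vorticity has size $L=\log(1/|x|)$ in a fixed sector, down to a shrinking radius $\ell(t)$. The outer scales then add up to a hyperbolic strain of size $L^2$, and the rest of the velocity has relative size $1/L$. Splittings of this kind go back to Kiselev and \v Sver\'ak \cite{KS} and to \cite{E}. Such a strain carries particles down the axis to the origin in finite time.

The vorticity in the sector is swept away and has to be replaced. We load the replacement into the initial datum by taking a supremum along trajectories. Up to logarithms, the quantity $r^2z$ is conserved until a particle arrives in the sector. A particle that arrives at distance $\rho$ thus started at $r\approx\rho^{3/2}$, with vorticity about $r/\rho\approx r^{1/3}$. This is the source of the exponent.

The datum depends on the flow, so we need a fixed point. Determining the datum from the later configuration is in the spirit of \cite{CMZ}, and Schauder's theorem is used in \cite{SWZZ} to construct self-similar profiles. As in \cite{GZZ}, the temperature is a perturbation. Here it is controlled by a Schauder estimate, because the velocity stays H\"older continuous up to time $T$.

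\section{Preliminaries}
\subsection{Notations}
Write $x=(x_1,x_2,z)$ and $r=(x_1^2+x_2^2)^{1/2}$, and let $(e_r,e_\varphi,e_3)$ be the cylindrical frame. Put $B_\rho=B(0,\rho)$ and $J=\operatorname{diag}(1,1,-2)$. Unless stated otherwise, $C$ denotes an absolute constant. The norm of an intersection is the sum of the norms.

For an axisymmetric flow without swirl we write $\omega=-r\Omega e_\varphi$. The vorticity equation becomes
\begin{equation}\label{Om}
\partial_t\Omega+u\cdot\nabla\Omega=f,\qquad f=\frac{\partial_r\theta}{r},\qquad |f|\le\min\Big\{|\nabla^2\theta|,\frac{|\nabla\theta|}{r}\Big\}.
\end{equation}
If $\Omega$ is axisymmetric and $\omega\in L^2\cap L^\infty$, set
\[
\BS[\Omega](x)=\frac1{4\pi}\int\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy .
\]
The field $u=\BS[\Omega]$ is bounded, divergence free and axisymmetric without swirl, and $\curl u=\omega$. With $d=|x-x'|$, it satisfies the classical estimates (see \cite{BCD})
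\begin{equation}\label{cl}
\begin{gathered}
\|u\|_{L^6}+\|\nabla u\|_{L^2}\le C\|\omega\|_{L^2},\qquad \|u\|_{C^{1,\alpha}}\le C_\alpha\|\omega\|_{L^2\cap C^\alpha},\\
|u(x)-u(x')|\le C\|\omega\|_{L^2\cap L^\infty}\,d\log(e+1/d).
\end{gathered}
\end{equation}
We also use the pointwise bound (see \cite{Dan} and \cite[Section 1]{HR})
\begin{equation}\label{pt}
|u_r/r|\le C\,|x|^{-2}*|\Omega|.
\end{equation}
For $0\le\gamma<1$, the integral of $r^{-\gamma}$ over any ball of radius $s$ is at most $C_\gamma s^{3-\gamma}$. Summing over dyadic shells gives
\begin{equation}\label{riesz}
\int_{|x-y|<s}|x-y|^{-2}r(y)^{-\gamma}\,dy\le C_\gamma s^{1-\gamma}.
\end{equation}
Finally, for two solutions of \eqref{eq}, the energy estimate for $Z=\|u-\tilde u\|_{L^2}^2+\|\theta-\tilde\theta\|_{L^2}^2$ gives
\begin{equation}\label{stab}
Z'\le C\big(1+\|\nabla u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big)Z.
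\end{equation}

\subsection{Coordinate transformation}
We impose no parity in $z$, so the singular point moves along the axis. In the frame attached to it the equations are
\begin{equation}\label{frame}
\partial_t\Omega+v\cdot\nabla\Omega=\frac{\partial_r\theta}r,\qquad
\partial_t\theta+v\cdot\nabla\theta=\Delta\theta,\qquad
v=\BS[\Omega]-\BS[\Omega](0).
\end{equation}
The vector $x_*(t)=\int_0^t\BS[\Omega(s)](0)\,ds$ is parallel to $e_3$. Replacing $x$ by $x-x_*(t)$ in a solution of \eqref{frame} gives a solution of \eqref{Om} and of the temperature equation, with $u=\BS[\Omega]$.

\subsection{The setup}\label{setup}
Let $\chi(s)=(1-|s-2|)_+$ and $\psi(s)=\min\{1,(s-1)_+\}$, and put
\[
c_0=\frac3{8\pi}\int_{\mathbb S^2}\chi(z/r)\,r^2z\,dS\in(0,1),\qquad c=c_0/4.
\]
Write $\omega_b=-r\Omega_be_\varphi$, and set $R=\delta/2$ and $b_0=1+2\|(1+r)\Omega_b\|_{L^2\cap L^\infty}$.

Three parameters are chosen, in this order: an absolute constant $A\ge1$, a large number $b$, and a small time $T$. With $\eps=A/(cb)$ and $\rho_*=e^{-b}$, we always require
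\begin{equation}\label{par}
b\ge\max\{10,b_0\},\qquad \eps\le\frac1{50},\qquad 8\rho_*\le R,\qquad AbT\le\frac{\rho_*}{100}.
\end{equation}
Proposition \ref{vel} fixes $A$ and $b$, and Proposition \ref{temp} adds one smallness condition on $T$. Define
\[
Y(t)=\frac1{c(T-t)},\qquad \ell(t)=e^{-Y(t)},\qquad L(\rho,t)=\min\big\{Y(t),\max\{b,\log(1/\rho)\}\big\}.
\]
Then $(\log\ell)'=-cY^2$, and \eqref{par} gives $Ab^2T\le1/100$ and $Y\ge2b$. The function $L\ge b$ is nonincreasing in $\rho$ and nondecreasing in $t$, and $L(\rho/k,t)\le L(\rho,t)+\log k$ for $k\ge1$. Hence
\begin{equation}\label{slow}
\int_0^{6\rho}L(s,t)\,ds\le C\rho L(\rho,t),\qquad \int_{B_\rho}L(|x|,t)^{5/2}dx\le C\rho^3L(\rho,t)^{5/2}.
\end{equation}
Without arguments, $L$ means $L(|x|,t)$.

The function that we want $\Omega$ to dominate is
\[
F(x,t)=\frac{\log(1/|x|)}{|x|}\,\chi\Big(\frac zr\Big)\,\psi\Big(\frac{|x|}{\ell(t)}\Big)\,\psi\Big(\frac R{|x|}\Big),
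\]
with $F=0$ on the axis. It is positive exactly where $\ell(t)<|x|<R$ and $1<z/r<3$. For $|x|\le1/4$ it satisfies $|\nabla F|\le C|x|^{-2}\log(1/|x|)$.

Let $\K$ be the set of continuous fields $v$ on $\R^3\times[0,T)$ that are divergence free and axisymmetric without swirl, vanish at $x=0$, and satisfy the following conditions for each $t$. Here $a=v_r/r$ and $d=|x-x'|$.
\begin{enumerate}
\item[(K1)] $\|v(t)\|_{C^{1/5}}\le Ab$, and $|v(x,t)-v(x',t)|\le e^{2Y(t)}d\log(e+1/d)$.
\item[(K2)] If $r>0$ and $|x|\le1/2$, then $|a|\le AL^2$ and $|v_3+2az|\le AL|x|$. If also $|x|\le\rho_*$, then $a\ge cL^2$.
\item[(K3)] If $|x|\le1/2$, $z\ge3r/4$ and $0<d\le r/10$, then
\[
|v(x,t)-v(x',t)-a(x,t)J(x-x')|\le ALd\Big(1+\Big(\frac r{|x|}\Big)^{1/4}\log\frac rd\Big).
\]
\end{enumerate}
This set is convex, and it is closed under locally uniform convergence.

By (K1), each $v\in\K$ has a unique flow $X_t$, consisting of volume-preserving homeomorphisms. By symmetry and uniqueness, the flow preserves the axis and each meridian half-plane. Let $\theta$ be the bounded solution of $\partial_t\theta+v\cdot\nabla\theta=\Delta\theta$ with datum $\theta_0$, and let $f=\partial_r\theta/r$. Define
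\begin{equation}\label{def}
\begin{gathered}
G(\xi)=\sup_{0\le s<T}F(X_s(\xi),s),\qquad \Omega^\sharp(X_t(\xi),t)=G(\xi),\\
\Omega^\flat(X_t(\xi),t)=\Omega_b(\xi)+\int_0^tf(X_s(\xi),s)\,ds.
\end{gathered}
\end{equation}
With $\Omega=\Omega^\sharp+\Omega^\flat$, set $\Phi(v)(t)=\BS[\Omega(t)]-\BS[\Omega(t)](0)$. A fixed point of $\Phi$ solves \eqref{frame} with initial value $\Omega_b+G$. The core of the paper is the following statement.

\begin{thm}\label{fix}
There is an absolute constant $A$ such that, for $b$ sufficiently large and then $T$ sufficiently small, $\Phi$ has a fixed point in $\K$.
\end{thm}

Call a pair of axisymmetric functions $(\Omega^\sharp,\Omega^\flat)$ \emph{admissible at time $t$} if:
\begin{enumerate}
\item[(A1)] $\Omega^\sharp\ge F(\cdot,t)$, and $\Omega^\sharp=0$ outside $\{\ell(t)/4\le|x|\le2R,\ z\ge-\eps r\}$.
\item[(A2)] $r\Omega^\sharp\le C_1L\,(r/|x|)^{1/4}$ where $z\ge r/4$, and $r\Omega^\sharp\le C_1Y(t)e^{Y(t)}$ everywhere.
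\item[(A3)] $\int_{B_\rho}(r\Omega^\sharp)^{5/2}dx\le C_1A\,L(\rho,t)^{5/2}\rho^3$ for all $\rho>0$.
\item[(A4)] $\|(1+r)\Omega^\flat\|_{L^2\cap L^\infty}\le b_0$.
\end{enumerate}
Here $C_1$ is the absolute constant of Proposition \ref{vort}. It is \emph{independent of $A$}. By \eqref{slow}, we may take it so large that $(F(\cdot,t),0)$ is admissible.

Section \ref{s3} shows that admissible pairs generate velocities satisfying (K1)--(K3). Sections \ref{s4} and \ref{s5} show that \eqref{def} is admissible.

\section{Estimates of the velocity}\label{s3}
\begin{prop}\label{vel}
Let $A$ be a sufficiently large absolute constant, and let $b$ be sufficiently large in terms of $A,b_0,R$. If $(\Omega^\sharp,\Omega^\flat)$ is admissible at time $t$ and $\Omega=\Omega^\sharp+\Omega^\flat$, then $v=\BS[\Omega]-\BS[\Omega](0)$ satisfies (K1)--(K3) at time $t$.
\end{prop}

\begin{proof}
We suppress $t$ and put $D=A^{2/5}$. We prove the upper bounds with $CD$ in place of $A$. This suffices, since $CD\le A$ for large $A$.

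\textbf{Step 1: averages of the vorticity.}
Let $\M(x,s)=s^{-3}\int_{B(x,s)}|\omega|$. Since $r|\Omega^\flat|\le b\min\{1,r\}$, (A3) and H\"older's inequality give
\begin{equation}\label{M0}
\int_{B_\rho}|\omega|^{5/2}\le C(DL(\rho))^{5/2}\rho^3,\qquad \M(0,\rho)\le CDL(\rho)\qquad(\rho>0).
\end{equation}
We claim that for $0<|x|\le3/4$ and $0<s\le10|x|$,
\begin{align}
\M(x,s)&\le CDL\,(|x|/s)^{4/5},\label{M1}\\
\M(x,s)&\le CDL\,\big((r+s)/|x|\big)^{1/4}\qquad\text{if }|z|\ge r/2.\label{M2}
\end{align}
For $s\ge|x|/100$ both follow from \eqref{M0}. Let $s<|x|/100$.

If $|z|\ge r/2$, then $B(x,s)\subset B_1\cap\{|z|\ge r/4\}$. So (A1), (A2) and (A4) give \eqref{M2}, and hence \eqref{M1}.

If $|z|<r/2$, then $B_{2|x|}$ contains at least $|x|/(Cs)$ disjoint rotations of $B(x,s)$ about the axis. By axisymmetry and \eqref{M0},
\[
\int_{B(x,s)}|\omega|^{5/2}\le C(DL)^{5/2}s|x|^2.
\]
H\"older's inequality gives \eqref{M1}.

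\textbf{Step 2: the strain and the remainder.}
Let $0<\rho=|x|\le1/2$ and $d=|x-x'|\le\rho$. The velocity generated by $\omega\mathbf 1_{|y|>4\rho}$ is smooth in $B_{3\rho}$. By symmetry and incompressibility, its gradient at $0$ is a multiple $\sigma J$ of $J$. Differentiating the Biot--Savart integral along the axis gives
\[
\sigma=\frac3{8\pi}\int_{|y|>4\rho}\Omega(y)\frac{r(y)^2y_3}{|y|^5}\,dy.
\]
On $B_{2\rho}$ its second derivatives are at most $C\int_{|y|>4\rho}|\omega||y|^{-4}dy\le CDL/\rho$, by \eqref{M0}.

For the remaining vorticity, the difference of the kernels at $x$ and $x'$ is at most $C|x-y|^{-2}+C|x'-y|^{-2}$ when $|x-y|<2d$. Otherwise it is at most $Cd|x-y|^{-3}$. Therefore
\begin{multline}\label{split}
|v(x)-v(x')-\sigma J(x-x')|\\
\le CDLd+C\int_0^{6d}\big(\M(x,s)+\M(x',s)\big)ds+Cd\int_d^{10\rho}\M(x,s)\frac{ds}s.
\end{multline}

Take $x'=0$. By \eqref{M0}, \eqref{M1} and \eqref{slow},
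\begin{equation}\label{lin}
|v(x)-\sigma Jx|\le CDL|x|.
\end{equation}
For $r\ge\rho/10$ this implies
\begin{equation}\label{asig}
|a(x)-\sigma|\le CDL.
\end{equation}
For $0<r<\rho/10$, take $x'=(0,0,z)$ in \eqref{split}. The vector $v(x')$ is vertical, and by \eqref{M2} the right-hand side is at most $CDLr$. So \eqref{asig} holds in this case too. Together, \eqref{lin} and \eqref{asig} give $|v_3+2az|\le CDL|x|$.

In the situation of (K3), the bound \eqref{M2} applies at both $x$ and $x'$. Moreover
\[
\int_d^{10\rho}\Big(\frac{r+s}\rho\Big)^{1/4}\frac{ds}s\le C+C\Big(\frac r\rho\Big)^{1/4}\log\frac rd.
\]
Thus (K3) follows from \eqref{split} and \eqref{asig}.

\textbf{Step 3: the size of the strain.}
By (A4), $\Omega^\flat$ contributes at most $Cb_0$ to $|\sigma|$. At most $CL$ dyadic shells meet $\{\max(4\rho,\ell/4)\le|y|\le1\}$, so (A1) and \eqref{M0}, applied to $r\Omega^\sharp$, give
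\[
\int_{|y|>4\rho}r\Omega^\sharp|y|^{-3}dy\le CDL^2.
\]
With \eqref{asig}, this proves $|a|\le CDL^2$.

Now let $\rho\le\rho_*$, so that $L=\min\{Y,\log(1/\rho)\}$. On the support of $\Omega^\sharp$ we have $r(y)y_3/|y|^2\ge-\eps$. On $\{y_3>0\}$ we use $\Omega^\sharp\ge F$. This gives
\begin{align*}
a(x)&\ge c_0\int_{\max(4\rho,2\ell)}^{R/2}\log\frac1s\,\frac{ds}s-C\eps DL^2-CDL\\
&\ge\frac{c_0}2\Big((L-\log4)^2-\log^2\frac2R\Big)-C\eps DL^2-CDL.
\end{align*}
Since $L\ge b$ and $\eps=A/(cb)$, the last expression is at least $cL^2$ when $b$ is large. This completes (K2).

\textbf{Step 4: global bounds.}
By \eqref{M0} and (A4), $\|\omega\|_{L^2}\le CDb$. Hence $\M(x,s)\le CDb\,s^{-3/2}$ for all $x$ and $s$. We also have
\[
\M(x,s)\le CDb\,s^{-4/5}\qquad(x\in\R^3,\ s>0).
\]
For $s\ge1/2$ this follows from the previous bound. For $s<1/2$, use \eqref{M0} if $|x|\le s$, \eqref{M1} if $s<|x|\le3/4$, and (A4) if $|x|>3/4$. In the first two cases note that $\rho^{4/5}L(\rho)\le Cb$ for $\rho\le1$.

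The kernel bounds of Step 2 now give $|\BS[\Omega](x)|\le C\int_0^\infty\M(x,s)\,ds\le CDb$ and
\[
|v(x)-v(x')|\le CDb\Big(\int_0^{6d}s^{-4/5}ds+d\int_d^\infty s^{-9/5}ds\Big)\le CDb\,d^{1/5}.
\]
Finally, $\|\omega\|_{L^2\cap L^\infty}\le CYe^Y$ by (A1), (A2) and (A4). Since $Y\ge b$ is large, \eqref{cl} gives the second bound in (K1).
\end{proof}

\section{Estimates of the transported vorticity}\label{s4}
In this section $v\in\K$, and we assume only \eqref{par} on the parameters. Along a trajectory $X_t=X_t(\xi)$ off the axis, write $r(t)$, $z(t)$ and $\kappa(t)=z(t)/r(t)$.

\subsection{Trajectories}
A time $s$ is a \emph{contact time} if $F(X_s,s)>0$. A trajectory is \emph{charged} if it has a contact time. Thus $\Omega^\sharp$ vanishes on uncharged trajectories. A trajectory is \emph{inner} if it stays in $B_{\rho_*}$ for all $t<T$, and \emph{outer} otherwise.

By (K1) and \eqref{par}, every trajectory has diameter at most $\rho_*/100$. Comparing with its position at a contact time, we see that a charged outer trajectory satisfies, for all $t,t'$,
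\begin{equation}\label{outer}
0.99\rho_*\le|X_t|\le2R,\qquad \tfrac34\le\kappa(t)\le4,\qquad r(t)\le2r(t'),\qquad L(|X_t|,t)\le2b.
\end{equation}

\begin{lemma}\label{traj}
On an inner trajectory off the axis, $(\log r)'=a\ge cL^2$. Whenever $\kappa\ge1/4$,
\begin{equation}\label{rates}
|(\log z)'+2a|\le a/10,\qquad |(\log\kappa)'+3a|\le a/10.
\end{equation}
If $s$ is a contact time, then
\begin{align}
&\kappa(t)>1\ \text{ and }\ z(t)>\ell(t)/2&&\text{for }t\le s,\label{before}\\
&-\eps\le\kappa(t)<3\ \text{ and }\ r(t)>\ell(t)/4&&\text{for }t\ge s.\label{after}
\end{align}
In particular, on a charged inner trajectory,
\begin{equation}\label{Llog}
\log(1/|X_t|)-\log4\le L(|X_t|,t)\le\log(1/|X_t|).
\end{equation}
\end{lemma}

\begin{proof}
By (K2), $z'=-2az+\mathfrak e$, where $|\mathfrak e|\le AL|X|\le\eps a|X|$. For $\kappa\ge1/4$ we have $|X|\le5z$, which gives \eqref{rates}. So $\kappa$ decreases while $\kappa\ge1/4$, and it cannot return to this range after leaving it. At $\kappa=-\eps$ we have $\kappa'=3\eps a+\mathfrak e/r>0$. This proves the assertions about $\kappa$.

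For $t\ge s$ we have $r(t)\ge r(s)>\ell(s)/\sqrt{10}>\ell(t)/4$.

Suppose $z(t)\le\ell(t)/2$ at some $t\le s$. Then $|X_t|<\ell(t)$, so $L=Y(t)$ and
\[
(\log z)'\le-1.9\,cY^2<(\log\ell)'.
\]
Hence $z\le\ell/2$ persists until time $s$. This contradicts $z(s)>|X_s|/\sqrt2>\ell(s)/2$.

Finally, \eqref{Llog} follows from $\ell(t)/4\le|X_t|<\rho_*$.
\end{proof}

\subsection{Estimates of the main term}
\begin{prop}\label{vort}
The function $\Omega^\sharp(\cdot,t)$ in \eqref{def} satisfies (A1)--(A3) for all $t<T$, with an absolute constant $C_1$ independent of $A$. Moreover, $rG\le C\log(1/|x|)$ on $B_{2R}$.
\end{prop}

\begin{proof}
The inequality $\Omega^\sharp\ge F$ holds by definition. The rest of (A1) follows from \eqref{outer} and Lemma \ref{traj}.

\textbf{Step 1: pointwise bounds.}
Let $x=X_t$, and let $s$ be a contact time. We must bound $r(t)F(X_s,s)$. On an outer trajectory, \eqref{outer} bounds it by $C\log(1/|x|)\le CL$, and $r/|x|\ge1/5$. From now on the trajectory is inner. We use \eqref{Llog} and the inequality $F(X_s,s)\le r(s)^{-1}\log(1/r(s))$.

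Suppose $\kappa(t)\ge1/4$ and $s\le t$. Then $\kappa(s)/\kappa(t)\le12$, so \eqref{rates} gives $r(t)\le3r(s)$. Also $r(t)\ge|x|/4$. Thus
\[
r(t)F(X_s,s)\le CL\le CL(r/|x|)^{1/4}.
\]

Suppose $s\ge t$, and put $\mu=r(s)/r(t)\ge1$. Integrating \eqref{rates} gives $\kappa(t)\le3\mu^{3.1}$ and $r(s)\ge z(s)/3\ge z(t)\mu^{-2.1}/3$. Therefore
\[
r(t)F(X_s,s)\le\mu^{-1}\Big(\log\frac3{z(t)}+2.1\log\mu\Big)\le CL\mu^{-0.8}\le CL\kappa(t)^{-1/4}\le CL\Big(\frac r{|x|}\Big)^{1/4}.
\]
For $t=0$, this and \eqref{Llog} also give the stated bound on $rG$.

If $\kappa(t)<1/4$, all contact times precede $t$, by \eqref{before}. Then $F(X_s,s)\le Y(t)/\ell(t)$. This proves (A2).

\textbf{Step 2: the integral bound.}
Fix $t$ and $\rho$, and put $\Lambda=L(\rho,t)$ and $\rho_j=2^{-j}\rho$. By Step 1 and \eqref{slow}, the part of $B_\rho$ where $z\ge r/4$ contributes at most $C\Lambda^{5/2}\rho^3$ to (A3).

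For $j\ge0$, let $E_j$ be the set of $x\in B_\rho$ with $z<r/4$ whose trajectory has a contact time $s$ with $\rho_j/2<r(s)\le\rho_j$. These trajectories are inner, and $s<t$. Since $r$ increases, every contact time of a point of $B_\rho\cap\{z<r/4\}$ falls under some $j$. We have $L(\rho_j/2,t)\le2(1+j)\Lambda$. As $|X_s|>\ell(s)$, it follows that $r(t)F(X_s,s)\le C2^j(1+j)\Lambda$. Hence, on $B_\rho\cap\{z<r/4\}$,
\begin{equation}\label{sum}
(r\Omega^\sharp)^{5/2}\le C\sum_{j\ge0}\big(2^j(1+j)\Lambda\big)^{5/2}\mathbf 1_{E_j}.
\end{equation}

We estimate $|E_j|$ by two observations about such a trajectory.

First, the contact is recent. For $s\le\tau\le t$, \eqref{after} gives $|X_\tau|\le4\rho$. By \eqref{Llog},
\[
L(|X_\tau|,\tau)\ge\max\{b,\log(1/\rho)-\log16\}\ge\Lambda/2.
\]
So $(\log r)'\ge c\Lambda^2/4$ on $[s,t]$. Since $r(t)/r(s)\le2^{j+1}$, we get
\[
t-s\le\tau_j:=\frac{4(1+j)}{c\Lambda^2}.
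\]

Second, the trajectory spends a definite time in $B_{5\rho_j}$. Between $s$ and $t$ the slope falls from above $1$ to below $1/4$. So \eqref{rates} gives $r(t)/r(s)\ge4^{1/3.1}>3/2$. While $r$ grows from $r(s)$ to $3r(s)/2$, the particle lies in $B_{5\rho_j}$, and $a\le4A(1+j)^2\Lambda^2$ by (K2). This stage lasts at least $\big(10A(1+j)^2\Lambda^2\big)^{-1}$.

By Fubini's theorem and conservation of volume,
\[
\frac{|E_j|}{10A(1+j)^2\Lambda^2}\le\int_{\max(0,t-\tau_j)}^t\big|X_\tau X_t^{-1}(E_j)\cap B_{5\rho_j}\big|\,d\tau\le\tau_j|B_{5\rho_j}|.
\]
Thus $|E_j|\le CA(1+j)^38^{-j}\rho^3$. Since $\sum_j(1+j)^{11/2}2^{-j/2}<\infty$, integrating \eqref{sum} proves (A3).
\end{proof}

\subsection{Regularity of the initial datum}
Here $C_*$ may depend on $A,b,R,T$, but not on $v\in\K$.

\begin{prop}\label{reg}
Let $N=1+3A/c$. The field $\omega_0^\sharp=-rGe_\varphi$, set equal to zero on the axis, satisfies \eqref{modulus}.
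\end{prop}

\begin{proof}
Let $\xi$ have a contact time $s$. Put $r_0=r(\xi)\le1/5$ and $H=\log(1/r_0)$. For $\xi'\ne\xi$, let
\[
q(\tau)=\frac{|X_\tau(\xi)-X_\tau(\xi')|}{r(\tau)},
\]
where $r(\tau)$ refers to the trajectory of $\xi$. We claim that
\begin{align}
|X_s|^{-1}\log(1/|X_s|)&\le C_*r_0^{-2/3}H^{1+A/c},\label{size}\\
\min\{1,q(s)\}&\le10\,q(0)^{1/2}H^{2A/c}.\label{sep}
\end{align}

\textbf{Step 1: proof of \eqref{size}.}
For outer trajectories this follows from \eqref{outer}. For an inner one, let $h=\log(1/z)$ on $[0,s]$. By \eqref{before} and \eqref{Llog}, $h\ge b$ and $L\ge h/2$. So \eqref{rates} gives $h'\ge1.9\,cL^2\ge cLh/2$. Also $h(s)\le\log(1/r(s))\le H$. Hence
\begin{equation}\label{intL}
\int_0^sAL\,d\tau\le\frac{2A}c\log H.
\end{equation}
On $[0,s]$ we have $(\log(r^2z))'=\mathfrak e/z\ge-\sqrt2AL$. Together with $z(0)>\ell(0)/2$, this yields
\[
|X_s|^3\ge r(s)^2z(s)\ge\tfrac12\ell(0)\,r_0^2H^{-3A/c}.
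\]
Since $\log(1/|X_s|)\le H$, we obtain \eqref{size}.

\textbf{Step 2: proof of \eqref{sep}.}
We show that, as long as $\tau\le s$ and $q\le1/10$,
\begin{equation}\label{ode}
(\log q)'\le k_0+k_1\log\frac1q,\qquad \int_0^sk_0\le\frac{2A}c\log H,\qquad \int_0^sk_1\le\log2,
\end{equation}
with nonnegative functions $k_0,k_1$.

On an inner trajectory, $a>0$ and $Jy\cdot y\le|y|^2$. So the term $aJ$ in (K3) increases the logarithm of the distance at rate at most $a=(\log r)'$. We may thus take $k_0=AL$ and $k_1=AL(r/|X|)^{1/4}$. The bound for $k_0$ is \eqref{intL}. By \eqref{rates} and $\kappa(s)>1$,
\[
\int_0^sk_1\le\eps\int_0^sa\,\kappa^{-1/4}\le\frac\eps{2.9}\int_1^\infty\kappa^{-5/4}d\kappa\le\log2.
\]
On an outer trajectory, (K2), (K3) and \eqref{outer} allow $k_0=14Ab^2$ and $k_1=2Ab$. The integral bounds then follow from $Ab^2T\le1/100$.

Multiply \eqref{ode} by $\exp\int_0^\tau k_1\in[1,2]$ and integrate. This gives
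\[
\log\frac1{q(\tau)}\,\exp\int_0^\tau k_1\ge\log\frac1{q(0)}-\frac{4A}c\log H.
\]
Suppose $q(0)^{1/2}H^{2A/c}<1/10$. Then the right-hand side is positive, so $q(\tau)\le q(0)^{1/2}H^{2A/c}$. By continuity this holds on all of $[0,s]$. In the opposite case \eqref{sep} is trivial.

\textbf{Step 3: conclusion.}
Let $d=|\xi-\xi'|$. The bounds on $F$ and $\nabla F$, and $F\ge0$, give
\[
F(X_s(\xi),s)-F(X_s(\xi'),s)\le C|X_s|^{-1}\log(1/|X_s|)\min\{1,q(s)\}.
\]
Taking the supremum over contact times and using \eqref{size} and \eqref{sep}, we get
\begin{equation}\label{G}
r_0G(\xi)\le C_*m(r_0),\qquad r_0\big(G(\xi)-G(\xi')\big)\le C_*m(r_0)(d/r_0)^{1/2}.
\end{equation}
These inequalities are trivial if $\xi$ is uncharged.

If $2d\ge\max\{r(\xi),r(\xi')\}$, the first inequality bounds both $|\omega_0^\sharp(\xi)|$ and $|\omega_0^\sharp(\xi')|$ by $C_*m(d)$. Otherwise the two radii are comparable and exceed $d$. Using \eqref{G} at both points,
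\[
|\omega_0^\sharp(\xi)-\omega_0^\sharp(\xi')|\le r_0|G(\xi)-G(\xi')|+d\,G(\xi')\le C_*m(r_0)(d/r_0)^{1/2}\le C_*m(d).\qedhere
\]
\end{proof}

\section{Gradient estimates of the temperature}\label{s5}
\subsection{Estimates of the remainder term}
\begin{prop}\label{temp}
For $v\in\K$,
\begin{equation}\label{sch}
\sup_{t<T}\big(\|\theta(t)\|_{C^{2,1/10}}+\|\theta(t)\|_{H^1}\big)+\|\nabla^2\theta\|_{L^2(0,T;L^2)}\le C_2,
\end{equation}
where $C_2$ depends only on $Ab$ and $\theta_0$. If $T$ is small in terms of $C_2$, then $\Omega^\flat(\cdot,t)$ satisfies (A4) for all $t<T$.
\end{prop}

\begin{proof}
For $t\le1$ the heat semigroup maps $C^{1/5}$ to $C^{2,1/10}$ with norm at most $Ct^{-19/20}$. By Duhamel's formula and (K1),
\[
\|\theta(t)\|_{C^{2,1/10}}\le\|\theta_0\|_{C^{2,1/10}}+CAb\int_0^t(t-s)^{-19/20}\|\theta(s)\|_{C^{2,1/10}}\,ds.
\]
The singular Gronwall inequality bounds this norm. The $L^2$ norm of $\theta$ does not increase, and
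\[
\frac d{dt}\|\nabla\theta\|_{L^2}^2+\|\Delta\theta\|_{L^2}^2\le(Ab)^2\|\nabla\theta\|_{L^2}^2.
\]
This proves \eqref{sch}.

By \eqref{Om}, $(1+r)|f|\le|\nabla^2\theta|+|\nabla\theta|$. Hence
\[
\int_0^T\|(1+r)f\|_{L^2\cap L^\infty}\,dt\le CC_2T^{1/2}\le\tfrac12
\]
for small $T$. The weight $1+r$ changes by at most a factor $2$ along a trajectory, and the flow preserves volume. So (A4) follows from \eqref{def} and the definition of $b_0$.
\end{proof}

\subsection{A priori estimates at the exponent \texorpdfstring{$1/3$}{1/3}}
This subsection is used only for Theorem \ref{global} and is independent of the construction above. A weighted energy estimate takes the place of the commutator estimate of \cite{HR}. The endpoint condition $\Omega\in L^{3,\infty}$ is the one used for the Euler equations in \cite{SWZ}.

\begin{prop}\label{apriori}
Let $(u,\theta)$ be an axisymmetric solution without swirl on $[0,T]$, continuous in time with values in every $H^s$. Let $\theta_0\in C_c^\infty$, and let $\omega_0$ have compact support. Then
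\[
\sup_{t\le T}\big(\|u(t)\|_{C^{1,1/3}}+\|\theta(t)\|_{C^{1,1/3}}\big)\le C,
\]
where $C$ depends only on $T$, $\theta_0$, and upper bounds for $\|\omega_0\|_{C^{1/3}}$ and for the radius of $\operatorname{supp}\omega_0$.
\end{prop}

\begin{proof}
All constants in this proof may depend on these quantities. The maximum principle and the energy estimate bound $\|\theta\|_{L^2\cap L^\infty}$ and $\|u\|_{L^2}$. Since $\omega_0$ vanishes on the axis, $|\Omega_0|\le Cr^{-2/3}$. As $\Omega_0$ has bounded support, $\|\Omega_0\|_{L^2\cap L^{3,\infty}}\le C$.

\textbf{Step 1: $\Omega$ is bounded in $L^2$.}
Let $g=(1+r^2)^{-1/2}$, so that $|\nabla g|+|\nabla^2g|\le Cg$. Put
\[
E=\|\Omega\|_{L^2},\qquad P=\|g\nabla\theta\|_{L^2},\qquad Q=\|g\nabla^2\theta\|_{L^2}.
\]
Since $g|\omega|\le|\Omega|$, estimating the curl and the divergence of $gu$ gives
\begin{equation}\label{gu}
\|gu\|_{H^1}+\|g\nabla u\|_{L^2}\le C(1+E).
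\end{equation}
An integration by parts gives
\[
\int g^2|\nabla\theta|^4=-\int\theta\operatorname{div}\big(g^2|\nabla\theta|^2\nabla\theta\big)\le C\Big(\int g^2|\nabla\theta|^4\Big)^{1/2}(P+Q).
\]
Thus $\|g|\nabla\theta|^2\|_{L^2}\le C(P+Q)$. Differentiate the temperature equation and test it with $g^2\nabla\theta$:
\[
\tfrac12(P^2)'+Q^2\le C\int g^2(|u|+|\nabla u|)|\nabla\theta|^2+CPQ\le C(1+E)(P+Q)+CPQ.
\]
By \eqref{Om},
\begin{equation}\label{fg}
|f|\le C\big(g^2|\nabla^2\theta|+g|\nabla\theta|\big),
\end{equation}
so $(E^2)'\le CE(P+Q)$. Adding the two differential inequalities gives
\[
(E^2+P^2)'+Q^2\le C(1+E^2+P^2).
\]
Hence $E$, $P$ and $\int_0^TQ^2$ are bounded.

\textbf{Step 2: $\Omega$ is bounded in $L^{3,\infty}$.}
By Step 1, \eqref{gu} and the Sobolev embedding, $gu$ is bounded in $L^\infty_tL^6$, and $g\nabla\theta$ is bounded in $L^2_t(L^3\cap L^6)$. So the right-hand side of
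\[
(\partial_t-\Delta)(g^2\theta)=-(gu)\cdot(g\nabla\theta)-2\nabla(g^2)\cdot\nabla\theta-\theta\,\Delta(g^2)
\]
is bounded in $L^2_tL^3$. Maximal regularity for the heat equation bounds $\nabla^2(g^2\theta)$, and hence $g^2\nabla^2\theta$, in $L^2_tL^3$. By \eqref{fg}, $f$ is bounded in the same space. Integrating \eqref{Om} along the flow gives $\|\Omega(t)\|_{L^{3,\infty}}\le C$.

\textbf{Step 3: $\omega$ is bounded.}
Let
\[
W(t)=e+\sup_{s\le t}\big(\|\omega(s)\|_{L^\infty}+\|r^{-1/3}\omega(s)\|_{L^\infty}\big).
\]
Split the convolution in \eqref{pt} at the distances $W^{-3}$ and $1$. Since $|\Omega|\le Wr^{-2/3}$, \eqref{riesz} bounds the near part by $C$. Each intermediate dyadic shell contributes at most $C\|\Omega\|_{L^{3,\infty}}$. The far part is at most $CE$. Therefore
\[
\|u_r/r\|_{L^\infty}\le C\log W.
\]

Let $U=1+\sup_{s\le t}\|u(s)\|_{L^\infty}$. The inequality $\|u\|_{L^\infty}\le C\|u\|_{L^2}^{2/5}\|\omega\|_{L^\infty}^{3/5}$ gives $U\le CW^{3/5}$. For $s\le t$ and $\tau\le1$, apply Duhamel's formula on $[(s-\tau)_+,s]$. With $S=\sup_{s\le t}\|\nabla\theta(s)\|_{L^\infty}$, we get
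\[
S\le C\tau^{-1/2}+C\tau^{1/2}US,\qquad \|\nabla\theta(s)\|_{C^{1/3}}\le C\tau^{-2/3}+C\tau^{1/3}US.
\]
Choose $\tau$ to be a small multiple of $U^{-2}$. Then $S\le CU$ and $\|\nabla\theta\|_{C^{1/3}}\le CU^{4/3}\le CW$. Since $\partial_r\theta$ vanishes on the axis, $|\partial_r\theta|\le CW\min\{1,r^{1/3}\}$.

For $\beta\in\{0,1/3\}$, \eqref{Om} gives
\[
(\partial_t+u\cdot\nabla)(r^{1-\beta}\Omega)=(1-\beta)\frac{u_r}r\,r^{1-\beta}\Omega+r^{-\beta}\partial_r\theta.
\]
So $W(t)\le C+C\int_0^tW\log W$. Hence $W$ and $\|\theta\|_{C^{1,1/3}}$ are bounded.

\textbf{Step 4: the H\"older norm.}
Let $V=e+\|\omega\|_{C^{1/3}}$. As $\|u\|_{L^2}$ and $\|\omega\|_{L^\infty}$ are bounded, the standard estimates \cite{BCD} give $\|u\|_{C^{1,1/3}}\le CV$ and $\|\nabla u\|_{L^\infty}\le C\log V$. The H\"older estimate for
\[
\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u+\curl(\theta e_3)
\]
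then reads $V(t)\le C+C\int_0^tV\log V$. Thus $V$ is bounded.
\end{proof}

\section{Proof of the main theorems}
\subsection{The fixed point}
\begin{proof}[Proof of Theorem \ref{fix}]
Choose $A$ and $b$ by Proposition \ref{vel}, and then $T$ by \eqref{par} and Proposition \ref{temp}. Applying Proposition \ref{vel} to $(F(\cdot,t),0)$ shows that $\K$ is nonempty.

For $v\in\K$, the pair \eqref{def} is admissible by Propositions \ref{vort} and \ref{temp}. The function $\Omega$ is continuous off the axis by Proposition \ref{reg}, and $r\Omega$ is bounded in $L^2\cap L^\infty$ on $[0,T']$ for each $T'<T$. So $\Phi(v)$ is continuous, and $\Phi(v)\in\K$ by Proposition \ref{vel}.

We show next that $\Phi(\K)$ is relatively compact. Let $v_n\in\K$ and $T'<T$.
\begin{itemize}
\item By (K1), the flows and their inverses are locally bounded and equicontinuous on $\R^3\times[0,T']$.
\item By Proposition \ref{reg}, the functions $rG_n$ are equicontinuous, and they are supported in $\overline{B_{2R}}$.
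\item By \eqref{sch} and the equation, $\theta_n$ and $\nabla\theta_n$ are bounded and equicontinuous in $(x,t)$.
\end{itemize}
Along a subsequence, all of these converge locally uniformly for $t<T$. The limiting flow maps are homeomorphisms that preserve the axis and its complement. By \eqref{def}, $\Omega_n$ converges locally uniformly on $\{r>0\}\times[0,T)$. The functions $r\Omega_n$ are uniformly bounded in $L^2\cap L^\infty$ for $t\le T'$. The Biot--Savart kernel is locally integrable and is square integrable at infinity. Hence $\Phi(v_n)$ converges locally uniformly.

For continuity, suppose also that $v_n\to v$ locally uniformly. By uniqueness, the limiting flow and temperature are those of $v$. It remains to identify the limit of $G_n(\xi)$ for $r(\xi)>0$.

The curves $s\mapsto X^n_s(\xi)$ have speed at most $Ab$, so they converge uniformly on the whole interval $[0,T)$. They stay in a fixed compact subset of $\R^3\setminus\{0\}$, because $r$ increases on inner trajectories and $|X_s|\ge0.99\rho_*$ on outer ones. On such a set $F(\cdot,s)$ is Lipschitz, uniformly in $s$. Hence $G_n(\xi)\to G(\xi)$, and so $\Phi(v_n)\to\Phi(v)$.

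Thus $\Phi$ is a continuous self-map, with relatively compact image, of a nonempty closed convex subset of the Fr\'echet space $C(\R^3\times[0,T);\R^3)$. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

\subsection{Blowup}
\begin{proof}[Proof of Theorem \ref{main}]
Let $v$ be the fixed point, and put $u_0=\BS[\Omega_b+G]$. Then $\omega_0=\omega_b+\omega_0^\sharp$, so (i) follows from Propositions \ref{vort} and \ref{reg}. Since $\omega_0$ is bounded with compact support, $u_0\in L^2$.

\textbf{Step 1: regularity before time $T$.}
Fix $T'<T$ and $0<\alpha<1/3$. Constants in this step may depend on both and on the solution. For $t\le T'$, (A1) and (A2) give $\Omega^\sharp\le Cr^{-3/4}\mathbf 1_{B_1}$. By (A4), \eqref{pt} and \eqref{riesz}, $a$ is bounded on $\R^3\times[0,T']$. So the maps $Z=X_s\circ X_t^{-1}$, $0\le s\le t\le T'$, satisfy
\[
C^{-1}\le r(Zx)/r(x)\le C.
\]
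By (K1), there is $\gamma\in(0,1]$ such that $|Zx-Zx'|\le Cd^\gamma$ for $d=|x-x'|\le1$.

For an axisymmetric field $w$ parallel to $e_\varphi$, define
\[
(\mathcal P_{s,t}w)(x)=\frac{r(x)}{r(Zx)}\,w(Zx).
\]
Then \eqref{def} says that
\begin{equation}\label{lag}
\omega(t)=\mathcal P_{0,t}\,\omega_0+\int_0^t\mathcal P_{s,t}\curl(\theta(s)e_3)\,ds.
\end{equation}

We claim that $\|\mathcal P_{s,t}w\|_{C^{\alpha\gamma}}\le C\|w\|_{C^\alpha}$. Let $\|w\|_{C^\alpha}=1$, so that $|w|\le\min\{1,r^\alpha\}$. Let $h=Cd^\gamma$ bound both $d$ and $|Zx-Zx'|$. If $r(x)$ is at most a large multiple of $h$, the values of $\mathcal P_{s,t}w$ at $x$ and $x'$ are both $O(h^\alpha)$. Otherwise the ratio of radii changes by $O(h/r(x))$ between $x$ and $x'$. The two values then differ by at most $Ch^\alpha+Ch\,r(x)^{\alpha-1}\le Ch^\alpha$. This proves the claim.

By \eqref{modulus}, \eqref{sch} and \eqref{lag}, $\omega$ is bounded in $C^{\alpha\gamma}$ on $[0,T']$. So $\nabla v$ is bounded, by \eqref{cl}. We may therefore take $\gamma=1$. Repeating the argument shows that $\BS[\Omega]$ is bounded in $C^{1,\alpha}$ on $[0,T']$.

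\textbf{Step 2: the equation.}
Return to the original frame as in Section 2.2, with $u=\BS[\Omega]$. We have $\omega\cdot\nabla u=(u_r/r)\omega$. So \eqref{lag} gives, in distributions,
\[
\partial_t\omega+\curl(u\cdot\nabla u-\theta e_3)=0.
\]
By \eqref{cl} and \eqref{sch}, $u\cdot\nabla u-\theta e_3$ is bounded in $L^2$ on $[0,T']$. Let $\mathbb P$ be the Leray projector. The field
\[
u(t)-u_0+\int_0^t\mathbb P(u\cdot\nabla u-\theta e_3)\,ds
\]
lies in $L^2+L^6$ and has zero curl and divergence, so it vanishes. Thus $(u,\theta)$ solves \eqref{eq}, and $u$ is Lipschitz on $[0,T']$ with values in $L^2$. Interpolating with Step 1 for a larger exponent gives $u\in C([0,T);C^{1,\alpha})$. With \eqref{sch}, this proves (ii).

\textbf{Step 3: the singularity.}
In the moving frame, take a point with $|x|=2\ell(t)$ and $z=2r$. By (A1) and (A4),
\[
|\omega(x,t)|\ge rF(x,t)-b_0r\ge\frac{Y(t)-\log2}{\sqrt5}-1\ge\frac{Y(t)}3=\frac1{3c(T-t)}.
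\]
By symmetry $\nabla v(0,t)=\sigma_*(t)J$, where $\sigma_*(t)=\lim_{x\to0}a(x,t)$. Near the origin $L=Y(t)$, so (K2) gives $cY^2\le\sigma_*\le AY^2$. The origin of the moving frame is the trajectory $x_*(t)$. This proves (iii).
\end{proof}

\subsection{Global regularity}
\begin{proof}[Proof of Theorem \ref{global}]
We use the following result of Hmidi and Rousset \cite[Theorem 1.1]{HR}. Let $s>5/2$, and let $u_0\in H^s$ be divergence free and axisymmetric without swirl. Let $\theta_0\in H^{s-2}\cap L^k$ be axisymmetric, with $k>6$ and $r^2\theta_0\in L^2$. Then \eqref{eq} has a unique global solution, which lies in $C([0,\infty);H^s\times H^{s-2})$.

Mollify $u_0$ with a radial, compactly supported kernel. The resulting fields $u_0^n$ are axisymmetric without swirl, lie in every $H^s$, and converge to $u_0$ in $L^2$. Their vorticities are bounded in $C^{1/3}$ and are supported in a fixed ball. The quoted theorem gives global smooth solutions with data $(u_0^n,\theta_0)$.

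By Proposition \ref{apriori}, these solutions are bounded in $C^{1,1/3}\times C^{1,1/3}$ on each interval $[0,T]$, uniformly in $n$. By \eqref{stab}, they form a Cauchy sequence in $C([0,T];L^2)$. The limit solves \eqref{eq} and obeys the same bounds.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BC} J. Bang, A. Cheskidov, Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data, arXiv:2611.18151.
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, \emph{Comm. Math. Phys.} 94 (1984), 61--66.
\bibitem{Chae} D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms, \emph{Adv. Math.} 203 (2006), 497--513.
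\bibitem{Chen} J. Chen, Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity, I and II, arXiv:2605.15149 and arXiv:2605.15130.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, \emph{Ann. PDE} 11 (2025), 19.
\bibitem{Dan} R. Danchin, Axisymmetric incompressible flows with bounded vorticity, \emph{Russian Math. Surveys} 62 (2007), 475--496.
\bibitem{E} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, \emph{Ann. of Math.} 194 (2021), 647--727.
\bibitem{EGM} T. M. Elgindi, T.-E. Ghoul, N. Masmoudi, On the stability of self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, \emph{Camb. J. Math.} 9 (2021), 1035--1075.
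\bibitem{GZZ} C. Gao, L. Zhang, X. Zhang, Existence of blowup solutions to Boussinesq equations on $\R^3$ with dissipative temperature, arXiv:2207.06581.
\bibitem{HR} T. Hmidi, F. Rousset, Global well-posedness for the Euler--Boussinesq system with axisymmetric data, \emph{J. Funct. Anal.} 260 (2011), 745--796; arXiv:1003.0436.
\bibitem{KS} A. Kiselev, V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, \emph{Ann. of Math.} 180 (2014), 1205--1220.
\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, Global regularity of axisymmetric Euler equations without swirl in higher dimensions, \emph{Acta Math. Sin. (Engl. Ser.)}, 2026.
\bibitem{SWZ2} F. Shao, D. Wei, Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.
\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang, Z. Zhang, Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity, arXiv:2605.19716.
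\bibitem{Shk} S. Shkoller, Incompressible Euler blowup below the $C^{1,1/3}$ threshold, arXiv:2603.10945.
\bibitem{Zh} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.
\end{thebibliography}

\end{document}
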